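\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Fp}{{\F_p}}
\newcommand{\Fq}{{\F_q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Curves of every genus]{Curves of every genus with many points:
An elementary construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Elkies, Howe, Kresch, Poonen,
Wetherell, and Zieve that every finite field admits curves of every
genus with many points.  Specifically, if $q$ is a power of a prime $p$
and $g\ge 0$, we construct a curve of genus $g$ over $\Fq$ with more
than $g/(8p^2)$ rational points.  The proof rests on one explicit tower
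of Artin-Schreier extensions.  It does not use class field theory, the
Golod-Shafarevich inequality, Jacobians, or the Weil bounds.  The same
tower shows that Ihara's constant is at least $1/3$ over $\F_2$ and at
least $1/2$ over $\F_3$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a power $q$ of $p$.  All curves in this paper are
smooth, projective, and geometrically irreducible.  We write $g(C)$ for
the genus of a curve $C$, and $N_q(g)$ for the largest number of rational
points on a genus-$g$ curve over $\Fq$.  The growth of this function is
measured by
$$A^{+}(q):=\limsup_{g\to\infty}N_q(g)/g
\text{\qquad and\qquad}
A^{-}(q):=\liminf_{g\to\infty}N_q(g)/g.$$

Let us first recall what is known about Ihara's constant $A^{+}(q)$.  It
is at most $\sqrt q-1$ by a theorem of Drinfel'd and
Vl\u adu\c t~\cite{DV}, and Ihara's curves~\cite{Ih} attain this bound
when $q$ is a square.  Serre~\cite{Se,Se-book} proved that it is positive
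for every $q$ by applying the Golod-Shafarevich inequality to class field
towers.  Beginning with Garcia and Stichtenoth~\cite{GS}, many authors
have obtained lower bounds from towers with explicit equations instead;
see the survey~\cite{Be}.  In particular, Bassa and
Ritzenthaler~\cite{BR} did so for all $q>3$.  For $q=2$ and $q=3$, the
only earlier proofs of positivity that we know use class field towers.

Serre~\cite{Se2} asked whether $A^{-}(q)$ is positive too.  Elkies, Howe,
Kresch, Poonen, Wetherell, and Zieve~\cite[Thm.~1.1]{EHKPWZ} showed that
it is.  Our purpose is to give a simpler proof of their theorem, in the
following explicit form.

\begin{thm}
\label{thm-main}
We have $N_q(g)>g/(8p^2)$ for all $g\ge 0$.  In particular,
$A^{-}(q)>0$ for every prime power $q$.
\end{thm}

We keep the outline of~\cite{EHKPWZ}, which is to find a tower of curves
with many points and to reach the remaining genera by degree-$2$ covers.
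There, the first step requires class field theory and the
Golod-Shafarevich inequality.  The second requires a count of places by
means of the Weil bounds, followed by a pigeonhole argument in the
Jacobian.  We avoid all of this by using covers of a special shape.  Call
a nonconstant separable map of curves $t\colon C\to\PP^1$ over $\Fp$
{\em admissible\/} if it is unramified away from the poles of $t$ and
every zero of $t$ is a rational point.  An admissible map of degree $n$
thus has $n$ distinct rational zeros.

\begin{prop}
\label{prop-tower}
For every power $n$ of $p$ there is an admissible map $C\to\PP^1$ of
degree $n$ with $g(C)\le 3n+1$.
\end{prop}

\begin{prop}
\label{prop-double}
Suppose $C\to\PP^1$ is admissible of degree $n\ge p$.  Then
$N_p(h)\ge n$ for every integer $h\ge (p+2)g(C)+pn$.
\end{prop}

We prove Proposition~\ref{prop-double} in Section~\ref{sec-double}, and
Proposition~\ref{prop-tower} and Theorem~\ref{thm-main} in
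Section~\ref{sec-asymptotic}.  From the theory of curves we use only
textbook material~\cite[Chaps.~1, 3, 4]{St}: differentials, the
Riemann-Roch theorem, the Hurwitz formula, and the behavior of places in
quadratic and Artin-Schreier extensions.  From algebra we use Hensel's
lemma, and the fact that the power series ring over a discrete valuation
ring is integrally closed~\cite[Thms.~19.4, 19.5]{Ma}.

In Section~\ref{sec-refinements} we observe that our tower also improves
the bounds of Duursma and Mak~\cite{DM} on $A^{+}(2)$ and $A^{+}(3)$.  We
do not reprove the refinements that accompany the main theorem
in~\cite{EHKPWZ}, which concern the growth of $A^{-}(q)$ with $q$ and the
torsion in Jacobians.

\section{Degree-2 covers}
\label{sec-double}

To prescribe the genus of a cover $z^2=f$, one must control the
multiplicities of the zeros of $f$.  We will take $f=t+w^p$, so that
$df=dt$ no matter what $w$ is.  Adding a $p$-th power in order to keep a
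derivative fixed is a familiar device; see for instance~\cite{Po}.  The
case $p=2$ and the twisting argument below are taken from~\cite{EHKPWZ}.

\begin{proof}[Proof of Proposition~{\rm\ref{prop-double}}]
Let $t$ be the given map, let $P_0,\dots,P_{n-1}$ be its zeros, and put
$g=g(C)$.

Suppose first that $p=2$.  The odd number $m=2h-4g+1$ exceeds $2g$, so
Riemann-Roch provides a function $f$ with polar divisor $mP_0$.  The
cover $B\to C$ defined by $z^2+z=f$ has a different of degree $m+1$, and
therefore $g(B)=h$.

Now let $p$ be odd.  Let $r$ be the total degree of the places at which
$t$ has a pole of odd order, so that $r\le n$ and $r\equiv n\pmod 2$.
Since $(p+1)/2$ is invertible modulo $p$, there are integers $j$ and $m$
with $0\le j<p$ and
\begin{equation}
\label{eqn-h}
h=2g-1+\frac{n+r}{2}+\frac{p+1}{2}\,j+pm.
\end{equation}
Our assumption on $h$ gives
$pm\ge pg+1+(p-1)\bigl(n-\frac{p+1}{2}\bigr)$, so $m>g$.
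Put $E=(2m-1)P_0$.  For $0\le i\le j$, Riemann-Roch provides a function
$w_i\in L(E+P_i)\setminus L(E)$.  The sum $w=w_0+\dots+w_j$ has polar
divisor $2mP_0+P_1+\dots+P_j$.

Let $f=t+w^p$.  Since $t$ and $w$ have no common pole, the polar divisor
of $f$ is the sum of those of $t$ and $w^p$.  Thus $f$ has degree
$n+p(2m+j)$, and the places where it has a pole of odd order have total
degree $r+j$.  Every zero of $f$ is simple, because $df=dt$ does not
vanish away from the poles of $t$.  The cover $B\to C$ defined by
$z^2=f$ therefore has a branch divisor of degree $n+p(2m+j)+r+j$.
By~(\ref{eqn-h}) and the Hurwitz formula, $g(B)=h$.

In both cases the cover is ramified, so $B$ is geometrically irreducible.
Let $B'$ be its quadratic twist, given by $z^2+z=f+1$ if $p=2$, and by
$z^2=\nu f$ for a nonsquare $\nu\in\Fp$ if $p$ is odd.  This curve also
has genus $h$.  Each $P_i$ either ramifies in both covers or splits in
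one of them.  Hence $\#B(\Fp)+\#B'(\Fp)\ge 2n$, and one of the two curves
has at least $n$ rational points.
\end{proof}

\section{Asymptotic lower bounds}
\label{sec-asymptotic}

In this section we write down a tower, bound its genera, and deduce
Theorem~\ref{thm-main}.

\subsection{An explicit tower}

Let $F_0=\Fp(t)$ and $y_0=1$.  Choose $y_1,y_2,\dots$ in an algebraic
closure of $F_0$ so that
\begin{equation}
\label{eqn-tower}
y_i^p-y_i=
\begin{cases}
t\,y_{i-1}^p & \text{if $i$ is odd;}\\
t\,y_{i-1}   & \text{if $i$ is even.}
\end{cases}
\end{equation}
Put $F_k=\Fp(t,y_1,\dots,y_k)$ and $n_k=[F_k:F_0]$.  Each extension
$F_k/F_{k-1}$ is separable of degree $1$ or $p$; we will not need to know
which.

\begin{lemma}
\label{lemma-basic}
Let $k\ge 0$.
\begin{enumerate}
\item[\rm(i)] The extension $F_k/F_0$ is unramified away from the poles
of $t$, and the place $t=0$ splits completely in it.
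\item[\rm(ii)] We have $n_k>k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An extension generated by a root of $X^p-X-a$ is unramified wherever
$a$ is regular, and is completely split wherever $a$ vanishes.  The $y_i$
are integral over $\Fp[t]$, so the right side of~(\ref{eqn-tower}) is
regular wherever $t$ is, and vanishes wherever $t$ does.

(ii) Let $\kappa$ be the residue field of a place of $F_k$ above $t=1$,
let $a_i\in\kappa$ be the residue of $y_i$, and let $\phi$ be the
$\Fp$-linear operator $a\mapsto a^p$ on $\kappa$.
By~(\ref{eqn-tower}), the element $(\phi-1)a_i$ is either $\phi a_{i-1}$
or $a_{i-1}$.  Since $\phi$ fixes $a_0=1$, it follows that
$(\phi-1)^ka_k=1$ and $(\phi-1)^{k+1}a_k=0$.  The elements
$(\phi-1)^ia_k$ with $0\le i\le k$ are therefore linearly independent
over $\Fp$, and so $n_k\ge[\kappa:\Fp]>k$.
\end{proof}

By~(i), the field $F_k$ has a place with residue field $\Fp$.  It is
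therefore the function field of a geometrically irreducible curve $C_k$
over $\Fp$, and $t\colon C_k\to\PP^1$ is admissible of degree $n_k$.

\subsection{The genus}

We will not compute the ramification at the individual steps of the
tower.  Instead we show that a small change in $t$ causes a small change
in all of the $y_i$ at once.

\begin{lemma}
\label{lemma-genus}
We have $g(C_k)\le 3n_k+1$.
\end{lemma}

\begin{proof}
Write $F=F_k$ and $s=1/t$.  The divisor of $dt$ has degree $2g(C_k)-2$,
and by Lemma~\ref{lemma-basic}(i) it is supported on the zeros of $s$.
Since $s$ has degree $n_k$, it is enough to prove that
\begin{equation}
\label{eqn-goal}
\ord_P(dt)\le 6\ord_P(s)
\end{equation}
for every place $P$ of $F$ at which $s$ vanishes.  Let $\OO\subset F$ be
the valuation ring of such a place, and let $v$ be its valuation, scaled
so that $v(s)=1$.

First we bound the $y_i$, for $0\le i\le k$.  We claim that
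\begin{equation}
\label{eqn-size}
v(y_i^p)\ge -3 \text{\quad for even $i$,}\qquad
v(y_i)\ge -2 \text{\quad for odd $i$.}
\end{equation}
This is clear when $v(y_i)\ge 0$, and in particular when $i=0$.
Otherwise $v(y_i^p)$ is the valuation of the right side
of~(\ref{eqn-tower}).  By induction this is at least $-3$ for even $i$
and at least $-4$ for odd $i$.  Since $p\ge2$, the claim follows.

Next we perturb $t$.  Let $u$ be an indeterminate.  Because $F/\Fp(t)$ is
separable, Hensel's lemma extends the substitution $t\mapsto t+s^6u$ to a
ring homomorphism $\theta\colon F\to F[[u]]$ with
$\theta(f)\equiv f\pmod u$ for all $f$.  Taking the coefficient of $u$
gives a derivation of $F$ that sends $t$ to $s^6$, so
\begin{equation}
\label{eqn-taylor}
\theta(f)=f+s^6\frac{df}{dt}\,u+\cdots.
\end{equation}
Let $R=\OO[[u]]$ and $\delta_i=\theta(y_i)-y_i$.  We claim that
\begin{equation}
\label{eqn-change}
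\delta_i\in s^2R \text{\quad for even $i$,}\qquad
\delta_i\in s^3R \text{\quad for odd $i$.}
\end{equation}
We have $\delta_0=0$.  For $i>0$, apply $\theta$ to~(\ref{eqn-tower}) and
subtract~(\ref{eqn-tower}).  Using~(\ref{eqn-size}), the inductive
hypothesis, and the fact that $\theta(t)\in s^{-1}R$, we obtain
$$e_i:=\delta_i^p-\delta_i=
\begin{cases}
s^6u\,y_{i-1}^p+\theta(t)\,\delta_{i-1}^p\in s^3R+s^{2p-1}R=s^3R
  & \text{if $i$ is odd;}\\
s^6u\,y_{i-1}+\theta(t)\,\delta_{i-1}\in s^4R+s^2R=s^2R
  & \text{if $i$ is even.}
\end{cases}$$
Since $\delta_i$ has no constant term, we have the $u$-adically
convergent expansion $\delta_i=-(e_i+e_i^p+e_i^{p^2}+\cdots)$.  This
proves~(\ref{eqn-change}).

In particular $\theta(t),\theta(y_1),\dots,\theta(y_k)$ lie in the
fraction field of $R$, and hence so does all of $\theta(F)$.  The ring
$\OO$ is a localization of the integral closure of $\Fp[s]$ in $F$, so it
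has a uniformizer $\pi$ that is integral over $\Fp[s]$.  As
$\theta(s)=s/(1+s^7u)$ lies in $R$, the element $\theta(\pi)$ is integral
over $R$.  But $R$ is integrally closed, so $\theta(\pi)\in R$.
Now~(\ref{eqn-taylor}) shows that $s^6\,d\pi/dt\in\OO$.  Since
$\ord_P(d\pi)=0$, this is~(\ref{eqn-goal}).
\end{proof}

\begin{remark}
The alternation in~(\ref{eqn-tower}) has the following origin.  Put
$U=\sum_j y_{2j}T^j$ and $V=\sum_j y_{2j+1}T^j$, and let $\phi$ raise the
coefficients of a series in $T$ to the $p$-th power.
Then~(\ref{eqn-tower}) reads
$$\phi\begin{pmatrix}U\\V\end{pmatrix}=
\begin{pmatrix}1&0\\t&1\end{pmatrix}
\begin{pmatrix}1&tT\\0&1\end{pmatrix}
\begin{pmatrix}U\\V\end{pmatrix}.$$
The product of the two matrices is the identity at $t=0$, and both it and
its inverse are polynomials in $t$.  These three properties account for
the splitting of $t=0$, for~(\ref{eqn-size}), and for~(\ref{eqn-change}).

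Frobenius equations of this kind, which come from the Lang isogeny, were
used by Nori~\cite{No} to construct unramified covers of the affine line.
The principle that their ramification can be bounded independently of the
number of unknowns goes back to Fontaine's work~\cite{Fo} on finite flat
group schemes; see~\cite{Ab,Ta} for analogues in characteristic $p$.  The
idea of measuring ramification by the size of a disc over which a cover
splits is also well known; compare~\cite{AS}.  Lemma~\ref{lemma-genus}
is an elementary instance of these ideas.
\end{remark}

\subsection{Curves of every genus}

\begin{proof}[Proof of Proposition~{\rm\ref{prop-tower}}]
The sequence $n_0,n_1,\dots$ starts at $1$, is multiplied by $1$ or $p$
at each step, and is unbounded by Lemma~\ref{lemma-basic}(ii).  Hence
$n=n_k$ for some $k$.  By Lemma~\ref{lemma-genus} we may take $C=C_k$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-main}}]
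Extending the base field shows that $N_q(g)\ge N_p(g)$, so we may assume
that $q=p$.

If $g<8p^2$, we need only a curve of genus $g$ with one rational point.
Take the smooth model of $z^2+z=x^{2g+1}$ if $p=2$, and of $z^2=f(x)$
with $f$ squarefree of degree $2g+1$ if $p$ is odd.  Each has a rational
point at infinity.

If $g\ge 8p^2$, let $n\ge p$ be the power of $p$ with
$8pn\le g<8p^2n$, and let $C$ be as in Proposition~\ref{prop-tower}.
Then
$$(p+2)g(C)+pn\le 2p(3n+1)+pn\le 8pn\le g,$$
so Proposition~\ref{prop-double} gives $N_p(g)\ge n>g/(8p^2)$.
\end{proof}

\section{Quantitative refinements}
\label{sec-refinements}

We close with a by-product of the construction.  Using class field
towers, Duursma and Mak~\cite{DM} showed that
$A^{+}(2)\ge 0.316999\ldots$ and $A^{+}(3)\ge 0.492876\ldots$.  These are
the best bounds recorded in~\cite{Be}, and we know of no later
improvement.

\begin{prop}
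We have $A^{+}(2)\ge 1/3$ and $A^{+}(3)\ge 1/2$.
\end{prop}

\begin{proof}
We have $\#C_k(\Fp)\ge n_k>k$.  Since $N_p(g)$ is finite for each $g$,
the genus of $C_k$ tends to infinity.  The first bound now follows from
Lemma~\ref{lemma-genus}.

For odd $p$, the proof of that lemma works with smaller exponents.
Because $3/p\le 1$, the induction for~(\ref{eqn-size}) gives
$v(y_i^p)\ge-2$ for even $i$ and $v(y_i)\ge-1$ for odd $i$.  Take
$\theta(t)=t+s^4u$.  Then $\delta_i\in sR$ for even $i$ and
$\delta_i\in s^2R$ for odd $i$, since inductively $e_i$ lies in
$s^2R+s^{p-1}R=s^2R$ for odd $i$ and in $s^3R+sR=sR$ for even $i$.  As
before we conclude that $\ord_P(dt)\le 4\ord_P(s)$.  Thus
$g(C_k)\le 2n_k+1$, which gives the second bound.
\end{proof}

\end{document}
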